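\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}

\title{Directed cycles of linear length in vertex transitive digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ma and Zhao recently found cycles of linear length in all connected vertex transitive graphs. For digraphs on $n$ vertices the best known bound has order $\sqrt n$. We prove that every connected vertex transitive digraph on $n\ge 2$ vertices has a directed cycle of length at least $cn$, where $c>0$ is an absolute constant.
\end{abstract}

Lov\'asz asked whether every connected vertex transitive graph has a Hamiltonian path. For over forty years the best general result was Babai's cycle of length $\sqrt{3n}$ \cite{babai}. DeVos \cite{devos} raised the exponent to $3/5$, and it then went to $13/21$ \cite{glsty}, $9/14$ \cite{nstw}, $2/3-o(1)$ \cite{bcps} and $1-o(1)$ (in \cite{lm2}, and in a draft by the authors of \cite{bcps}). Ma and Zhao \cite{mz} have now obtained a linear bound.

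The directed problem is older, going back to Rankin's work on change ringing \cite{rankin}. It is also more general, since an edge may be replaced by two opposite arcs. Much less is known about it. The first lower bound that grows with $n$, of order $n^{1/3}$, is due to Buci\'c, Hendrey, Mohar, Steiner and Yepremyan \cite{bhmsy}, and the best bounds we know of are the following.

\begin{theorem}[Li and Methuku \cite{lm}]\label{known}
Every connected vertex transitive digraph on $n\ge2$ vertices has a directed cycle of length $\Omega(\sqrt n)$. Infinitely many have no directed cycle longer than $11n/12$.
\end{theorem}

We close this gap up to a constant factor: Theorem~\ref{main} gives a directed cycle of length $cn$, with no assumption on the degree. This contains the linear bound of Ma and Zhao, which we do not use.

Like Ma and Zhao, we divide into cases according to the growth of balls. Their way of merging cycles rests on Mader's theorem on undirected paths, so the cases need different arguments here. When balls grow very quickly, we join random paths at a sequence of scales (Proposition~\ref{fast}). When some ball of bounded radius is small, we reduce to an abelian group (Proposition~\ref{slow}). In the remaining case the digraph is wrapped around a long circle. We send many disjoint paths around this circle and splice them into one cycle (Proposition~\ref{middle}).

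From now on, walks, paths and cycles are directed unless we say otherwise, and a cycle may have length two. We let $D$ be a connected digraph on $n$ vertices with a transitive group $G$ of automorphisms, so $D$ is strongly connected. Distances $d(x,y)$ and diameters refer to the underlying graph, and $\beta(r)$ is the size of a ball of radius $r$ in that graph. We write $B(x,r)$ for the set of vertices reachable from $x$ by a walk of length at most $r$, and $b(r)=|B(x,r)|$. By double counting, each vertex lies in exactly $b(r)$ of these sets. For $H\le G$, the digraph $D/H$ is obtained by contracting the orbits of $H$.

The one deep tool we need is the following consequence of the theory of approximate groups. It collects Corollaries 1.5, 2.4 and 2.5 of \cite{tt}, where in the last we pass to a normal core.

\begin{theorem}[Tessera and Tointon \cite{tt}]\label{structure}
For every positive integer $\kappa$ there is an integer $C$ such that the following hold whenever $r\ge C$ and $\beta(r)\le r^\kappa$.
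\begin{enumerate}
\item[(a)] $\beta(R)\le CR^\kappa$ for all $R\ge r$.
\item[(b)] There are normal subgroups $H\le N$ of $G$ such that $|G:N|\le C$, the group $N/H$ is nilpotent of class at most $C$, the orbits of $H$ have diameter at most $r^{2/3}$, and the vertex stabilizers of $G/H$ on $D/H$ have order at most $C$.
\item[(c)] If $r$ is the diameter of $D$, then (b) holds with $N/H$ abelian.
\end{enumerate}
\end{theorem}

We also need two facts about directed balls. The first is a directed form of the isoperimetric argument of Coulhon and Saloff-Coste \cite{csc}; compare \cite{bhmsy}.

\begin{lemma}\label{balls}
Let $R\ge1$ be an integer.
\begin{enumerate}
\item[(a)] Either $b(R)\ge\exp(R^{0.1}/3)$ or $b(R)>\beta(\lfloor R^{0.9}\rfloor)/2$.
\item[(b)] There is an integer $0\le r<R$ such that, for all $x,y$,
\[|B(x,r)\setminus B(y,r)|\le d(x,y)\big(b(R)^{1/R}-1\big)b(r).\]
\end{enumerate}
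\end{lemma}

\begin{proof}
(a) Let $r=\lfloor R^{0.9}\rfloor$ and $|X|\le\beta(r)/2$. Choose uniformly a vertex $x_0$, a vertex $x_r$ within distance $r$ of it, and a shortest undirected path between them, padded with repetitions to $x_0,\dots,x_r$. With probability at least $|X|/2n$ we have $x_0\in X$ and $x_r\notin X$. So for some $i$ the pair $(x_i,x_{i+1})$ leaves $X$ with probability at least $|X|/2rn$. This pair has an invariant law, so in some orbit of arcs or reversed arcs at least this proportion leaves $X$. An orbit forms a regular digraph, so equally many of its arcs enter and leave $X$. Hence $X$ has at least $|X|/2r$ out-neighbours outside $X$. Apply this to $B(x,0),\dots,B(x,R-1)$.

(b) Choose $r<R$ with $b(r+1)\le b(R)^{1/R}b(r)$. If $xy$ is an arc, then $B(x,r)$ and $B(y,r)$ both lie in $B(x,r+1)$. This settles adjacent pairs, and the triangle inequality does the rest.
\end{proof}

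We begin with fast growth. A long connecting path would cut through many paths already built, so we choose the connecting paths of all scales in advance and give priority to the longer ones. The difficulty is that the unmatched last vertices of our paths might lie far from the unmatched first vertices. A variance bound rules this out.

\begin{proposition}\label{fast}
For every $r_0$ there is $c>0$ such that, if $n\ge2$ and $\beta(r)\ge\min\{r^{2000},n\}$ for all $r\ge r_0$, then $D$ has a cycle of length at least $cn$.
\end{proposition}

\begin{proof}
If $b(r)>n/2$ then $b(2r)=n$. So Lemma~\ref{balls}(a) gives $b(r)\ge\min\{r^{1200},n\}$ for all large $r$. Fix a small $\varepsilon_0>0$, assume that $n$ is large, and put
\[k_i=\lceil\varepsilon_i^{-1/20}\rceil,\qquad \varepsilon_{i+1}=\varepsilon_i/k_i.\]
Implicit constants below do not depend on $\varepsilon_0$ or $i$. Let $I$ be least with $b(k_I)=n$.

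Independently, make each vertex a \emph{hub} of at most one of the following kinds: a hub of level $0$, with probability $\varepsilon_0$, or an \emph{entry} or an \emph{exit} of level $i$, with probability $\varepsilon_i$ each $(1\le i\le I)$. Let $V_i$ be the set of hubs of level $i$ or $i+1$, and let $\delta_i=\Pr(v\in V_i)=\Theta(k_i^{-20})$.

For each $i\le I$ and each ordered pair $x\ne y$ with $y\in B(x,k_i)$, choose a uniformly random shortest path from $x$ to $y$, give it one of $k_i^{12}$ colours at random, and declare it open with probability $p_i=k_i^6/(\delta_ib(k_i))$. We have $p_i\le1$, since $k_i^{1200}\le b(k_i)\le n$ for $i<I$ and $k_{i+1}\le k_i^2$. An open path with both ends in $V_i$ is a \emph{connector} of level $i$. A connector of level $i$ \emph{survives} unless
\begin{itemize}
\item it meets a connector of level at least $i$ with which it has no common end, or
\item it has a common end with another connector of the same level and colour.
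\end{itemize}

The expected number of connectors of level $j$ is at most $n\delta_jk_j^6$. By symmetry, the expected number through a given vertex is $O(k_j^{-13})$. Connectors without a common end occur independently. So a given connector of level $i$ fails the first test with probability $O(k_i^{-12})$, and it fails the second with probability $O(k_i^{-6})$. The expected number of failures at level $i$ is therefore $O(\delta_in)$.

For disjoint $S,T\subseteq V_i$, let $e_i(S,T)$ count the pairs $(x,y)\in S\times T$ with $y\in B(x,k_i)$, and let $X(S,T)$ count the open ones. Given the hubs, $X$ is binomial, so $\E\exp(p_ie_i/2-X)\le1$. Summing over $S,T$ and using Jensen's inequality gives $\E\max_{S,T}(p_ie_i/2-X)\le\delta_in\log3$. Let $Z_i$ be the maximum of $e_i(S,T)$ over those $S,T$ with no survivor of level $i$ from $S$ to $T$. For such sets $X$ is at most the number of failures, so
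\begin{equation}\label{holes}
\E Z_i=O\big(n\,b(k_i)\,\delta_i^2k_i^{-6}\big).
\end{equation}

We now define the \emph{chains} of level $i$. These are disjoint sequences of hubs, in which each hub is joined to the next by a survivor. Let $a_in$ be their expected number; by induction $a_i\le\varepsilon_i$. The chains of level $0$ are the single hubs of level $0$.

Given the chains of level $i<I$, write $k=k_i$. Put each chain into one of the classes $1,\dots,k$, using a uniform random label at its first hub. Retain each hub of level $i+1$ with probability $a_i/\varepsilon_i$, using a second label. The retained entries form class $0$ and the retained exits form class $k+1$, as sequences of length one. Every class has expected size $a_in/k$. For $0\le j\le k$, match the last hubs of class $j$ to the first hubs of class $j+1$ greedily, going through the survivors of level $i$ in order of colour. The survivors of one colour form a matching, so no ties need to be broken. The resulting concatenations that run from class $0$ to class $k+1$ are the chains of level $i+1$. The law of the whole construction is $G$-invariant.

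Fix $i<I$ and $j$. Let $S$ and $T$ be the sets of unmatched last hubs of class $j$ and unmatched first hubs of class $j+1$. They have the same expected size, so every vertex lies in each of them with the same probability $\alpha$. Put $F(x)=|T\cap B(x,k)|/b(k)$. We claim that
\begin{equation}\label{variance}
\operatorname{Var}F(x)=O(k^{-108}).
\end{equation}

To see this, resample the choices made at one vertex $v$, including those for the pairs $(v,y)$. Only connectors with an end at $v$ appear or disappear. Let $Y_l$ count the connectors of level $l$ with an end at $v$ in the two runs, and let $Y=\sum_lk_lY_l$. Since $\E Y_l^2=O(\delta_lk_l^{12})$, Minkowski's inequality gives $\E Y^2=O(1)$. The survivors of level $i$ through any one vertex pairwise have a common end, so there are at most $2k_i^{12}$ of them. Deleting and then inserting connectors one at a time, we see that the set of survivors of level $i$ changes by $O(k_i^{12}Y)$ elements.

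Inserting or deleting one vertex or edge changes a greedy matching of level $i$ by $O(k_i^{12})$ edges. Indeed, it creates at most two discrepancies between the sets of currently unmatched vertices, processing a colour never increases their number, and an edge is treated differently only if it contains one. Let $\Delta_i$ count the chains of level $i$, taken with their classes, that occur in just one run. Then the matchings of level $i$ change by $O(k_i^{25}(\Delta_i+1+Y))$ edges in all. A changed chain of level $i+1$ contains $v$, a changed edge or a changed chain of level $i$. So
\[\Delta_{i+1}+1+Y\le k_i^{26}(\Delta_i+1+Y).\]
As $k_0\cdots k_i\le1/\varepsilon_{i+1}\le k_i^{21}$, the set $T$ changes by $\Delta=O(k^{546}(1+Y))$ elements. The squares of the changes in $F(x)$ sum over $x$ to at most $\Delta^2/b(k)$. The Efron--Stein inequality now gives $\sum_x\operatorname{Var}F(x)=O(nk^{1092-1200})$, which proves \eqref{variance}.

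The matching is maximal, so
\[\E Z_i\ge\E e_i(S,T)=n\,b(k)\,\E[1_S(x)F(x)]\ge n\,b(k)\big(\alpha^2-O(k^{-54})\big).\]
With \eqref{holes} this gives $\alpha=O(\delta_ik^{-3})$. Since $a_{i+1}\ge a_i/k-\sum_j\alpha$, we obtain $a_{i+1}/\varepsilon_{i+1}\ge a_i/\varepsilon_i-O(1/k_i)$. Thus $a_I\ge\varepsilon_I/2$ if $\varepsilon_0$ is small enough.

Let $M$ be the number of chains of level $I$ and let $z=\lfloor\sqrt{Z_I}\rfloor$. By \eqref{holes} there is an outcome with $M-4z\ge\varepsilon_In/4$. Form a digraph on these chains, whose arcs are the survivors of level $I$ from last hubs to first hubs. As $e_I(S,T)=|S||T|$, it has an arc from any $z+1$ chains to any $z+1$ others. Following \cite{bks}, run a depth first search until the finished and unvisited sets have equal size. The stack is then a path missing at most $2z$ chains. An arc from its last $z+1$ chains to its first $z+1$ gives a cycle through at least $M-4z$ chains.

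Each chain contains $\varepsilon_0/\varepsilon_I$ hubs of level $0$. We thus have a closed walk $P_1P_2\cdots P_q$ made of $q\ge\varepsilon_0n/4$ survivors, of which only cyclically consecutive ones can meet. Label the vertices of $P_j\setminus P_{j-1}$ by $j\in\mathbb Z_q$. Along an arc of the walk the label changes by $0$ or $\pm1$, and these changes sum to $q$. When the walk is decomposed into cycles, the changes along one of them sum to a nonzero multiple of $q$. That cycle has length at least $q$.
\end{proof}

The other two cases both use the following observation. An \emph{ear} of a vertex set $U$ is a walk with both ends, and no inner vertex, in $U$.

\begin{observation}\label{ears}
Suppose that every vertex can reach $U$, and be reached from $U$, by walks of length at most $C$. Then an undirected walk of length $r$ with ends in $U$ can be turned, by inserting detours that retrace themselves, into at most $2r$ ears of length at most $2C+1$, each traversed forwards or backwards.
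\end{observation}

\begin{proof}
Take shortest paths $P_v$ from $U$ to $v$ and $Q_v$ from $v$ to $U$. Use the ears $P_vQ_v$ for the vertices of the walk and $P_u\,uv\,Q_v$ for its arcs.
\end{proof}

\begin{proposition}\label{slow}
For every sufficiently large $r$ there is $c>0$ such that, if $n\ge2$ and $\beta(r)\le r^3$, then $D$ has a cycle of length at least $cn$.
\end{proposition}

\begin{proof}
Here \emph{bounded} means bounded in terms of $r$, and we assume that $n$ is large. Apply Theorem~\ref{structure}(b) with $\kappa=3$, and let $N/H=N_1\ge N_2\ge\cdots$ be the lower central series. Fix a vertex of $D/H$, and let $S$ consist of the elements of $N_1$ that move it by at most $2C+1$. Then $|S|$ is bounded, and $S$ generates $N_1$ because $N$ has at most $C$ orbits.

Suppose that $[x,y]$ has order greater than $r^2$ modulo $N_3$ for some $x,y\in S$. Let $e=\lfloor r/(20C+10)\rfloor$ and consider
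\[x^iy^j[x^e,y^k][x,y^l]\equiv x^iy^j[x,y]^{ek+l}\pmod{N_3},\qquad 0\le i,j,k,l<e.\]
These elements are distinct, since their commutators with $x$ and $y$ determine $j$ and $i$. Each moves our vertex by at most $r$. So $e^4\le Cr^3$, which is false for large $r$. Hence $N_2/N_3$ has bounded exponent, as do all later factors, and $|N_2|$ is bounded.

Let $M\le N$ be generated by the preimage of $N_2$ and the vertex stabilizers of $N$. Then $|M/H|$ is bounded, so the orbits of $M$ have bounded size. The abelian group $A=N/M$ acts freely on $D'=D/M$ with at most $C$ orbits. The preimage of a cycle of $D'$ contains a cycle at least as long, so it suffices to find a cycle of length $|A|/8$ in $D'$.

The orbits of $A$ on vertices and arcs form a multidigraph of bounded size. A closed walk there lifts to a walk from some $v$ to $av$, and $a\in A$ is called its voltage. Every element of $A$ is a voltage, so the voltages of the cycles (including loops) generate $A$. One of them, say $z$, therefore has an order $\ell$ that tends to infinity with $n$. Its cycle lifts to disjoint cycles of length at least $\ell$, which we call \emph{strands}. The group $J=A/\langle z\rangle$ permutes the strands regularly, and we may assume that $J$ is nontrivial.

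By Observation~\ref{ears}, the ears of length at most $2C+1$ of the union of the strands define a connected Cayley digraph on $J$. Take a minimal generating subset, a member $s$ of it, and the subgroup $J_1$ generated by the other members. Traversing the cosets of $J_1$ in turn shows by induction that there is a Hamiltonian path, as in \cite{hs}. In the last coset we may instead go to the vertex from which $s$ leads back to the start. This gives a cycle $R_1,\dots,R_q$ of strands with $q\ge\max\{2,|J|/2\}$.

For $i=1,\dots,q$ in turn, choose an ear $E_i$, which we may take to be a path, from $R_i$ to $R_{i+1}$. It has $\ell$ translates under $\langle z\rangle$. Only boundedly many of these meet earlier ears, since only boundedly many strands lie within bounded distance of $R_i$. For $i\ge2$, at least $\ell/3$ translates start at least halfway around $R_i$ from the end of $E_{i-1}$. So we can choose disjoint ears with this property. Joining them along the strands gives a cycle of length at least $(q-1)\ell/2\ge|A|/8$.
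\end{proof}

This leaves the following case.

\begin{proposition}\label{middle}
For every $r_0$ there are $r_1$ and $c>0$ with the following property. Suppose that $n\ge2$, that $G$ has at most $\log_2n$ orbits on arcs, that the diameter $\gamma$ satisfies $n\le\gamma^{2001}$, and that $\beta(r)\ge r^3$ for $r_0\le r\le r_1$. Then $D$ has a cycle of length at least $cn$.
\end{proposition}

We prepare the proof with four lemmas, and assume these hypotheses until it is complete. We choose integers $m$, $h$, $r_1$ in this order, each large in terms of $r_0$ and the earlier ones, and we assume that $n$ is larger still. Constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $r_0$. Those in $O_m(\cdot)$ may also depend on $m$ and $h$.

Our first task is to wrap $D$ around a circle. Take $H$ and $N$ from Theorem~\ref{structure}(c), fix a vertex $o$, and let $U=No$. All orbits of $N$ have size $|U|\ge n/C$. The quotient $D/H$ has degree $O(\log n)$ and diameter at least $\gamma/2$. So the elements of $N/H$ that move $Ho$ by at most $2C+1$ form a generating set $S$ of size $\log^{O(1)}n$, whose Cayley graph has diameter $\Omega(\gamma)$. The random walk on this graph thus has spectral gap $O(\gamma^{-1}\log n)$. As $N/H$ is abelian, there is a nonzero homomorphism $\chi:N/H\to\mathbb R/\mathbb Z$ with
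\[\sum_{g\in S}\big(1-\cos2\pi\chi(g)\big)\le\gamma^{-1}\log^{O(1)}n.\]
After multiplication by $C!$, it is still nonzero, it vanishes on all vertex stabilizers, and its values on $S$ are within $\gamma^{-1/3}$ of $0$.

In each orbit of $N$ choose a vertex $v$ within distance $C$ of $o$, taking $v=o$ in $U$, and give $gv$ the value $\chi(g)$. Along an arc the value changes by a real number of size at most $\gamma^{-1/3}$, which we call its \emph{duration}. Durations are $N$-invariant, and we add them with signs along undirected walks. The durations of the closed undirected walks form a group $L\mathbb Z\subseteq\mathbb Z$. Here $L\ne0$, since otherwise $\chi$ would lift to a homomorphism from $N$ to $\mathbb R$.

By Observation~\ref{ears}, some ear of $U$ of length at most $2C+1$ has nonzero duration. Rescale all durations, and $L$ with them, so that these ears have durations in $[-1,1]$ and one has duration $1$. Taking $L$ positive, we have $L=\Omega(\gamma^{1/3})$. An arc from $gv$ to $g'v'$ has the same duration as a shortest undirected path from $go$ to $g'o$, and this is $O(1)$ by Observation~\ref{ears}. The \emph{time} $\phi(v)\in\mathbb R/L\mathbb Z$ is the duration of any walk from $o$ to $v$. Until the final step we work in intervals of length $\log^{O(1)}n$, where we treat times as real numbers.

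A \emph{step} is a walk from $U$ to $U$ of length at most $6C+3$ and duration in $[1,3]$. A \emph{unit step} is one of duration $1$. Let $\Gamma$ be the digraph on $U$ whose arcs are given by the steps. Appending two unit steps to one of the above ears shows that its ends have a common out-neighbour in $\Gamma$. So $\Gamma$ is connected, $N$ is transitive on it, and its distances are within a constant factor of those in $D$. \emph{From here to the end of the proof of Proposition~\ref{middle}, the symbols $d$, $\beta$, $B$ and $b$ refer to $\Gamma$.} The whole setting is preserved if we reverse all arcs and negate $\phi$.

An average ball of $D$ has at least a $1/C$ fraction of its vertices in $U$, so $\beta(r)=\Omega(r^3)$ for $r\le r_1$. Let $t\ge r_1$ be least with $b(t)\le\exp(t^{0.1}/2)$. By minimality and Lemma~\ref{balls}(a),
\begin{equation}\label{growth}
t=O(\log^{10}n),\qquad b(r)=\Omega(r^{2.7})\quad\text{for }r\le t.
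\end{equation}
By Lemma~\ref{balls}(b) there is $t'<t$ with
\begin{equation}\label{overlap}
|B(x,t')\setminus B(y,t')|\le d(x,y)\,t^{-0.9}\,b(t')\quad\text{for all }x,y\in U.
\end{equation}

The \emph{layer} $\Lambda_\tau$ is the set of $x\in U$ with $\phi(x)\in[\tau,\tau+1)$. The map $g\mapsto\phi(go)$ is a homomorphism whose image contains $1$. So every layer has the same size $k=|U|/L$, and $k\ge b(t)/(3t+1)$ is large.

\begin{lemma}\label{order}
Every layer has an ordering $x_1,\dots,x_k$ with $d(x_j,x_{j+1})=O(t^{0.1})$.
\end{lemma}

\begin{proof}
Let $q=\lceil3t^{0.1}\rceil$. By Lemma~\ref{balls}(b) and its reverse, two vertices at distance at most $2$ have a common descendant and a common ancestor within $q$ steps.

Join two vertices of $\Lambda_\tau$ by an undirected walk in $\Gamma$, and lift the times along it to real heights. After adding a closed walk we may assume that both ends have height in $[\tau,\tau+1)$. If a highest vertex is above $\tau+3q+3$, bypass it through a common ancestor of its two neighbours. Closed walks of length $O(q)$ have duration zero, so the other heights do not change. The new vertices are above $\tau$, and lower by at least $1$ than the removed one. So this process terminates. Treat the vertices below $\tau-3q-3$ in the same way using descendants. Then move each vertex into $\Lambda_\tau$ by $O(q)$ unit steps, forwards or backwards.

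This shows that joining the pairs at distance $O(q)$ makes $\Lambda_\tau$ a connected graph. The cube of a connected graph has a Hamiltonian path \cite{karaganis}, and this is the required ordering.
\end{proof}

A \emph{route} is a concatenation of steps, regarded as a walk in $D$. It has $O(1)$ vertices in any unit interval of time, and never goes back in time by more than $O(1)$. A \emph{random route} consists of a route $W_x$ from each $x\in U$, chosen at random so that $gW_x$ has the law of $W_{gx}$ for $g\in N$. One example is a uniformly random unit step. Another is a \emph{jump} of radius $r$, which picks a uniform $y\in B(x,r)$ and then a uniform route to $y$ with fewest steps. To \emph{complete} a route to a later layer, we append random unit steps until it ends in that layer.

The orbits of $N$ have equal size, so an invariant function $F$ satisfies
\[\sum_{x\in U}F(x,v_0)=\sum_{v\in Nv_0}F(o,v)\]
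for every vertex $v_0$ of $D$. We refer to this identity as double counting. Apply it to $\Pr(v\in W_x)$, restricted to the pairs with $\phi(v)-\phi(x)$ in a suitable interval. For any random route, any vertex $v$ and any interval $I$ of length $|I|\ge1$, we get
\begin{equation}\label{load}
\sum_{x\in U,\ \phi(x)\in I}\Pr(v\in W_x)=O(|I|).
\end{equation}
This holds for completed routes too, as they are initial parts of a random route. Furthermore, a long run of unit steps has exactly one end of a step in each half-open unit interval that it crosses. So double counting shows that a random route, completed to a later layer $\Lambda_\sigma$, carries the measure $1_{\Lambda_\tau}$ exactly to $1_{\Lambda_\sigma}$.

A \emph{flow} is a nonnegative weighting of walks, and the \emph{load} of a vertex is the total weight of the walks containing it. Two measures on $U$ are \emph{$T$-close} if one can be turned into the other by moving mass over distances at most $T$. The next lemma makes a measure exactly uniform. We need exactness because losing even one path would break the cycle.

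\begin{lemma}\label{flow}
Let $0<\rho\le\alpha\le1$ and let $T\ge1$ be an integer. Let $\mu\le\alpha$ be a measure on $\Lambda_\tau$ that is $T$-close to $\rho1_{\Lambda_\tau}$. If $\sigma-\tau=\log^{O(1)}n$ is at least a sufficiently large constant times $T\rho^{-1}\log^3n$, then there is a flow along routes from $\mu$ to $\rho1_{\Lambda_\sigma}$ with all loads $O(\alpha)$.
\end{lemma}

\begin{proof}
Choose $r\ge T$ with $r=O(T\log n)$ and $\beta(r)\le2\beta(r-T)$. Let $J(x,\cdot)$ be the uniform distribution on the undirected ball of radius $r$ about $x$. As in Valiant's routing scheme \cite{valiant}, pass the mass that must move from $x$ to $x'$ through a uniform vertex within distance $r-T$ of $x$. This gives
\[\mu-\rho1_{\Lambda_\tau}=\sum_{x\in\Lambda_\tau}\sum_yw(x,y)(1_x-1_y),\qquad|w|\le2J.\]

By Lemma~\ref{balls}(b) there is a radius $r'=O(r\rho^{-1}\log n)$ for which the endpoint laws of jumps from vertices at distance at most $r$ differ by at most $\rho/4$ in $\ell^1$. Make such a jump and complete it to $\Lambda_{\tau'}$, where $\tau'=\tau+3(r+r')+2$. Let $P(x,u)$ be the probability that the result ends at $u$. This is the restriction of an invariant function, namely the probability that $u$ ends a step in a long run of unit steps after the jump. So double counting gives
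\[\sum_{x\in\Lambda_\tau}\sum_yJ(x,y)\,|P(x,u)-P(y,u)|\le\rho/4\quad\text{for every }u\in\Lambda_{\tau'}.\]
Pairing the positive and negative parts of each $w(x,y)(P(x,\cdot)-P(y,\cdot))$, we obtain
\[\mu P=\rho1_{\Lambda_{\tau'}}+\sum_{u,u'}\pi(u,u')(1_u-1_{u'}).\]
Here $\pi\ge0$ has both marginals at most $\rho/2$, and is supported on pairs at distance $O(r+r')$.

By Lemma~\ref{balls}(b) again, there is $r''=O((r+r')\log n)$ such that $B(u,r'')$ and $B(u',r'')$ share at least half their vertices for all these pairs. Let $K_u$ be the uniform distribution on $B(u,r'')$, and $K_{uu'}$ that on the intersection. Thus $K_{uu'}\le2\min\{K_u,K_{u'}\}$. From $u\in\Lambda_{\tau'}$ send to $y$, along the routes of a jump, the amount
\[\rho K_u(y)+\sum_{u'}\big(\pi(u,u')-\pi(u',u)\big)K_{uu'}(y).\]
This lies between $0$ and $2\rho K_u(y)$. Its sum over $y$ is $\mu P(u)$, and its sum over $u$ is $\sum_u\rho K_u(y)$. So completing to $\Lambda_\sigma$ delivers exactly $\rho1_{\Lambda_\sigma}$. By \eqref{load}, the two stages have loads $O(\alpha)$ and $O(\rho)$.
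\end{proof}

Rounding a flow gives disjoint paths, but no control over which path goes where. To regain some control, we force the paths at regular intervals through small subdigraphs, constructed as follows.

Let $h$ be divisible by $24$. Take a route of unit steps through $o$ from time $-h/4$ to time $h/4$, and erase its loops to get a path $Z$. Choose a vertex of $Z$ at time $O(1)$ and call it the \emph{root}. An \emph{out-walk} follows $Z$ from the root to its end, makes a jump of radius $h/24$, and is completed to $\Lambda_h$. By \eqref{growth} and \eqref{load}, it contains a given vertex of time at least $h/2$ with probability $O(h^{-1.7})$. So two independent out-walks meet at such a time with probability $O(h^{-0.7})$, and we can fix $m$ out-walks that are pairwise disjoint from time $h/2$ on. Symmetrically, fix $m$ \emph{in-walks} ending at the root. An in-walk and an out-walk meet only at the root.

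Let $\Sigma$ be the union of these $2m$ walks, and $|\Sigma|\ge m$ its number of vertices. For $g\in N$ we call $g\Sigma$ a \emph{station} with \emph{base} $go$. Put $p=\lfloor k/|\Sigma|^2\rfloor$ and $\rho=p/k$, so that $1/(2|\Sigma|^2)\le\rho\le1/m$.

\begin{lemma}\label{stations}
For every $\tau$ there is a sequence of $p$ disjoint stations with bases in $\Lambda_\tau$, such that consecutive bases are at distance $O_m(t^{0.1})$ and the sum of the unit masses at the bases is $O_m(t^{0.1})$-close to $\rho1_{\Lambda_\tau}$.
\end{lemma}

\begin{proof}
Take a maximal family of disjoint stations with bases in $\Lambda_\tau$. We count as Babai and DeVos do \cite{babai,devos}. A member of the family meets $g\Sigma$ for at most $|\Sigma|^2|N_o|$ elements $g\in N$. So for $X\subseteq\Lambda_\tau$, at least $|X|/|\Sigma|^2$ members meet a station based in $X$. In the ordering of Lemma~\ref{order}, let $X_i=\{x_j:(i-1)k/p<j\le ik/p\}$, so that $|\Sigma|^2\le|X_i|=O_m(1)$. By Hall's theorem there are distinct members of which the $i$th meets a station based in $X_i$. For the last assertion, move from the $i$th base to $x_j$ a mass equal to the length of $[i-1,i]\cap[(j-1)\rho,j\rho]$.
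\end{proof}

Fix such stations for each $\tau$, and let $A_\tau$ be their sequence of roots. A \emph{switch} with inputs $a,a'$ and outputs $z,z'$ is a subdigraph that contains disjoint paths from $a$ to $z$ and from $a'$ to $z'$, and also disjoint paths from $a$ to $z'$ and from $a'$ to $z$. The following lemma is the heart of this case.

\begin{lemma}\label{window}
Let $\log^{14}n\le\tau'-\tau\le2\log^{14}n$, write $A_\tau=(a_1,\dots,a_p)$, and let $E\subseteq\{1,\dots,p-1\}$. There is $E'\subseteq E$ with $|E'|\ge|E|/\log^{40}n$ such that $A_\tau$ can be joined to $A_{\tau'}$ by pairwise disjoint paths and switches, where the switches have inputs $a_i,a_{i+1}$ for $i\in E'$. Every vertex used lies on an out-walk of a station at $\tau$, lies on an in-walk of a station at $\tau'$, or has time in $[\tau+h/2,\tau'-h/2]$.
\end{lemma}

\begin{proof}
We first give each root a random walk that is unlikely to meet any fixed walk from another root. Let $s$ be a power of two with $t^{0.8}/2<s\le t^{0.8}$. Let $W$ be the random route that makes jumps of radii $1,2,4,\dots,s$, then a jump of radius $t'$, and then unit steps. If $u=\phi(v)-\phi(x)\ge1$, then
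\begin{equation}\label{spread}
\Pr(v\in W_x)=O(\min\{u,s\}^{-1.7}).
\end{equation}
Indeed, we may assume that $u$ is large. Let $j$ be the largest power of two not exceeding $\min\{u/12,s\}$. The jumps of radii $1,\dots,j$ take time at most $6j$ and miss $v$. They end at any given vertex with probability at most $1/b(j)$. Applying \eqref{load} to the rest of the route gives the bound $O(j/b(j))$, and \eqref{spread} follows from \eqref{growth}.

Put $\tau_0=\tau+10t$ and $\tau_1=\tau+20t$. For $a\in A_\tau$, let $R_a$ be a uniformly random out-walk of its station, followed by $W$ up to $\Lambda_{\tau_1}$. Call a vertex \emph{early} if its time is less than $\tau+2h/3$. An early vertex can lie on $R_a$ only if it is in the station of $a$. The ends of all the out-walks are distinct, so \eqref{load} gives $\sum_a\Pr(v\in R_a)=O(1/m)$ for every other vertex $v$. Walks from different roots can meet only after time $\tau+h-O(1)$. So if $P$ is any possible value of $R_{a'}$ with $a'\ne a$, then summing the smaller of $O(1/m)$ and \eqref{spread} along $P$ gives
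\begin{equation}\label{miss}
\Pr(R_a\text{ meets }P)=O(m^{-0.4}+ts^{-1.7})=O(m^{-0.4}+t^{-0.36}).
\end{equation}

Next we build the switches. An \emph{outlet} is a translate under $N$ of the union of $Z$ and the $m$ out-walks of $\Sigma$. Form $\widehat R_a$ by stopping $R_a$ at $\Lambda_{\tau_0}$ and attaching a uniformly random outlet whose copy of $Z$ starts there. By \eqref{spread} and double counting, this outlet contains a given vertex with probability $O_m(s^{-1.7})$. So for $a\ne a'$, independent copies of $\widehat R_a$ and $\widehat R_{a'}$ meet with probability at most $1/10$.

Let $i\in E$, and take such copies for $a=a_i$ and $a'=a_{i+1}$. Suppose that their last jumps go from $x$ to $y$ and from $x'$ to $y'$. We have $d(x,x')=O(t^{0.8})$. So by \eqref{overlap}, with probability $1-O(t^{-0.1})$ both $y$ and $y'$ lie in $B(x,t')\cap B(x',t')$. On this event we form a second pair by sending $x$ to $y'$ and $x'$ to $y$ along uniform routes with fewest steps, keeping everything before $x,x'$ and after $y,y'$. Conditional on the event, the two pairs have the same law. So with probability at least $1/2$ the event holds and both pairs are disjoint pairs.

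Condition on this, and let $Q_i$ be the union of the two pairs. It consists of a switch from $a_i,a_{i+1}$ to the roots of the two outlets, together with the out-walks of the outlets, which meet the switch only at its outputs. It has $O(t)$ vertices. Each root is an input for at most two indices $i$, so $\sum_i\Pr(v\in Q_i)=O_m(1)$ for every $v$.

We now select many $Q_i$ that leave room for the other roots. Let $f_a(Q)=\Pr(R_a\text{ meets }Q)$ for a fixed $Q$. By \eqref{spread} and \eqref{miss}, every value of $Q_i$ has $f_a(Q_i)\le1/4$ unless $a$ is one of its inputs. Also
\[\sum_af_a(Q_i)=O(t),\qquad\sum_i\E f_a(Q_i)=O_m(t).\]
Call $Q_i$ \emph{heavy} for $a$ if $f_a(Q_i)\ge\eta=1/(100\log n)$. Two of the $Q_i$ \emph{clash} if they meet or are heavy for a common root. Sample the $Q_i$ independently, and select each with probability $\theta=2/\log^{40}n$. A given $Q_i$ is heavy for $O(t/\eta)$ roots, so it clashes with another selected one with probability $O_m(\theta t^2/\eta^2)=o(1)$.

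For each $a$, the sum of $f_a(Q_i)$ over the selected $Q_i$ that are not heavy for $a$ has independent terms in $[0,\eta]$ and mean at most $\eta$. By Chernoff's bound, all these sums are at most $1/4$ with probability at least $1-n^{-20}$. Hence there is an outcome in which they are all at most $1/4$ and at least $\theta|E|/2$ of the selected $Q_i$ clash with no other selected one. Let $E'$ index the latter. If $a$ is not one of their inputs, then at most one of them is heavy for $a$, so $R_a$ avoids them all with probability at least $1/2$.

Finally we route the paths. From each root $a$ that is not an input, send a unit of flow along $R_a$ conditioned to avoid the $Q_i$ with $i\in E'$. From each output, send $1/m$ along each out-walk of its outlet and complete to $\Lambda_{\tau_1}$. There are $p$ sources in all. An early vertex, or a vertex of an outlet before time $\tau_0+h$, carries flow from at most one source. Every other vertex has load $O(1/m)$, by the bounds above and \eqref{load}.

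The measure delivered to $\Lambda_{\tau_1}$ is therefore $O(1/m)$ everywhere. By Lemma~\ref{stations} it is $O(t)$-close to $\rho1_{\Lambda_\tau}$, and hence to $\rho1_{\Lambda_{\tau_1}}$. Lemma~\ref{flow} carries it to $\rho1_{\Lambda_\sigma}$, where $\sigma=(\tau+\tau')/2$. The same construction in reverse, with no switches, gives a flow from $\rho1_{\Lambda_\sigma}$ to the unit masses on $A_{\tau'}$. Together these form a flow of value $p$ with all loads at most $1$, which meets the switches only at their outputs. By Menger's theorem its support contains $p$ disjoint paths from the sources to $A_{\tau'}$. We extend each switch by the two paths leaving its outputs.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{middle}]
Divide $\mathbb R/L\mathbb Z$ into intervals of equal length $w$, where $\log^{14}n\le w\le2\log^{14}n$. We apply Lemma~\ref{window} to these intervals in order. By its last sentence, the subdigraphs chosen for different intervals meet only in their common roots. We record our choices in an auxiliary digraph whose vertices are the roots and the switches. It has an arc for each path, and arcs joining each switch from its inputs and to its outputs.

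When we reach time $\tau$, every component of the part built so far meets $A_\tau$. Choose $E$ so that the pairs $a_ia_{i+1}$ with $i\in E$ form a spanning tree on these components. The next interval then reduces the number of components from $|E|+1$ to $|E|+1-|E'|$. So only one component remains after $O(\log^{41}n)$ intervals, and we have far more intervals than that.

At the end the auxiliary digraph is connected, and each vertex has equal in-degree and out-degree. Take an Euler tour. At each switch it pairs the inputs with the outputs, and this pairing is realized by two disjoint paths. We obtain a single cycle of $D$ that crosses every interval $p$ times. Arcs have duration $O(1)$, so its length is $\Omega(pL)=\Omega(\rho n)$.
\end{proof}

It remains to put the three cases together.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that every connected vertex transitive digraph on $n\ge2$ vertices has a directed cycle of length at least $cn$.
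\end{theorem}

\begin{proof}
Delete orbits of arcs under $G$ for as long as $D$ stays connected. If the remaining orbits are added one at a time, each at least halves the number of components. So at most $\log_2n$ remain.

Choose $r_0$ large enough for Proposition~\ref{slow}, and at least the constant $C$ of Theorem~\ref{structure} for $\kappa=2000$. Take $r_1$ from Proposition~\ref{middle}. If $\beta(r)\le r^3$ for some $r_0\le r\le r_1$, apply Proposition~\ref{slow}. If $\beta(r)\ge\min\{r^{2000},n\}$ for all $r\ge r_0$, apply Proposition~\ref{fast}. Otherwise $\beta(r)\le r^{2000}$ for some $r$ between $r_0$ and the diameter $\gamma$. Theorem~\ref{structure}(a) then gives $n\le C\gamma^{2000}\le\gamma^{2001}$, and Proposition~\ref{middle} applies.
\end{proof}

We have no explicit value for $c$, because the constants in Theorem~\ref{structure} are ineffective. By Theorem~\ref{known}, it cannot exceed $11/12$ even for large $n$. Whether undirected graphs always have cycles of length $(1-o(1))n$ is a question that our method does not decide.

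\begin{thebibliography}{99}
\bibitem{babai} L. Babai, Long cycles in vertex-transitive graphs, \emph{J. Graph Theory} 3 (1979), 301--304.
\bibitem{bks} I. Ben-Eliezer, M. Krivelevich and B. Sudakov, Long cycles in subgraphs of (pseudo)random directed graphs, \emph{J. Graph Theory} 70 (2012), 284--296.
\bibitem{bcps} M. Buci\'c, M. Christoph, A. Pokrovskiy and R. Steiner, Towards the Lov\'asz conjecture via sublinear expanders, arXiv:2606.09742.
\bibitem{bhmsy} M. Buci\'c, K. Hendrey, B. Mohar, R. Steiner and L. Yepremyan, Long cycles in vertex transitive digraphs, arXiv:2602.16333.
\bibitem{csc} T. Coulhon and L. Saloff-Coste, Isop\'erim\'etrie pour les groupes et les vari\'et\'es, \emph{Rev. Mat. Iberoamericana} 9 (1993), 293--314.
\bibitem{devos} M. DeVos, Longer cycles in vertex transitive graphs, arXiv:2302.04255.
\bibitem{glsty} C. Groenland, S. Longbrake, R. Steiner, J. Turcotte and L. Yepremyan, Longest cycles in vertex-transitive and highly connected graphs, \emph{Bull. London Math. Soc.} 57 (2025).
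\bibitem{hs} W. Holszty\'nski and R. F. E. Strube, Paths and circuits in finite groups, \emph{Discrete Math.} 22 (1978), 263--272.
\bibitem{karaganis} J. J. Karaganis, On the cube of a graph, \emph{Canad. Math. Bull.} 11 (1968), 295--296.
\bibitem{lm} B. Li and A. Methuku, Long directed cycles in vertex-transitive digraphs, arXiv:2607.05807.
\bibitem{lm2} B. Li and A. Methuku, A nearly linear bound for the Lov\'asz conjecture, arXiv:2609.38135.
\bibitem{mz} J. Ma and Z. Zhao, Linear circumference in vertex-transitive graphs, arXiv:2610.02053.
\bibitem{nstw} S. Norin, R. Steiner, S. Thomass\'e and P. Wollan, Small hitting sets for longest paths and cycles, preprint, 2025.
\bibitem{rankin} R. A. Rankin, A campanological problem in group theory, \emph{Proc. Cambridge Philos. Soc.} 44 (1948), 17--25.
\bibitem{tt} R. Tessera and M. C. H. Tointon, A finitary structure theorem for vertex-transitive graphs of polynomial growth, \emph{Combinatorica} 41 (2021), 263--298; arXiv:1908.06044.
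\bibitem{valiant} L. G. Valiant, A scheme for fast parallel communication, \emph{SIAM J. Comput.} 11 (1982), 350--361.
\end{thebibliography}

\end{document}
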